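# Blow-up of the critical norm for the heat equation with critical exponent in dimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite time blow-up for $u_t=\Delta u+|u|u$ in $\mathbb R^6$, or in a smooth bounded domain of $\mathbb R^6$, with no assumption of symmetry, sign or size. We prove that the critical $L^3$ norm tends to $+\infty$ and the energy to $-\infty$ at the blow-up time. This answers the question of Brezis and Cazenave at the Sobolev exponent in the borderline dimension six, where type II blow-up does occur. We also show that a single bubble can only concentrate at the rate $(T-t)^{5/4+o(1)}$. The proofs use an inner-outer decomposition of a given solution, with a weighted energy in the role of the scaling parameter.

## 1. Introduction

Throughout, $\Omega$ is either $\mathbb R^6$ or a bounded domain of $\mathbb R^6$ with smooth boundary. We are concerned with the problem

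$$
\begin{cases}
u_t=\Delta u+|u|u&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\text{in }\Omega.
\end{cases}\tag{1.1}
$$

For $u_0$ in $L^\infty(\Omega)$ or $L^3(\Omega)$ there is a unique maximal classical solution, bounded on compact subintervals of $(0,T)$. In the second case it is continuous with values in $L^3$. If $T<\infty$, then $\|u(t)\|_{L^\infty}\to\infty$; see [1, 21, 25]. Problem (1.1) is the gradient flow of

$$
E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac13|u|^3 .
$$

Both $E$ and the $L^3$ norm are invariant under the scaling of the equation. The positive steady states in $\mathbb R^6$ are the bubbles

$$
U_{\Lambda,\xi}(x)=\Lambda^{-2}U\Big(\frac{x-\xi}{\Lambda}\Big),\qquad U(y)=\Big(1+\frac{|y|^2}{24}\Big)^{-2}.
$$

For the equation $u_t=\Delta u+|u|^{p-1}u$ in dimension $n$, Brezis and Cazenave [1, Open problem 7] asked whether the scaling invariant $L^{n(p-1)/2}$ norm must blow up when $T<\infty$. Mizoguchi and Souplet [19] proved this for blow-up of type I, that is, when $(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}$ is bounded. By [10, 12, 18], this covers $p<p_S:=\frac{n+2}{n-2}$. Miura and Takahashi [17] gave a positive answer in $\mathbb R^n$ for $p>p_S$.

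At $p=p_S$ the answer depends on the dimension, as the formal analysis of [8] suggests. It is negative for $n=3,4,5$, where a bubble can concentrate in finite time with bounded energy [6, 7, 22]. For $n\ge7$, such concentration was excluded near the ground state [3], for nonnegative solutions [24], and for radial solutions [16].

Dimension six lies between these regimes. Harada [13] constructed a type II solution of (1.1), in which a bubble of scale $(T-t)^{5/4}|\log(T-t)|^{-15/8}$ forms on top of an ODE blow-up. So the question cannot be reduced to a type I estimate. The critical norm of his solution does blow up, however. The closest earlier results are those of Harada [14], who classified the dynamics near $U$, and of Jeong and Kim [15], who classified the radial solutions that stay bounded in $\dot H^1(\mathbb R^6)$. Our first theorem covers all solutions.

**Theorem 1.1.** *Let $u_0\in L^3(\Omega)$ and $T<\infty$. Then*

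$$
\lim_{t\to T}\|u(t)\|_{L^3(\Omega)}=\infty .
$$

*If $\Omega$ is bounded, or if $u_0\in\dot H^1(\mathbb R^6)$, then $E(u(t))\le-c|\log(T-t)|$ for $t$ near $T$, with an absolute constant $c>0$.*

*Moreover, for bounded $\Omega$ the map $u_0\mapsto T\in(0,\infty]$ is continuous on $L^3(\Omega)$.*

In particular, a solution whose energy is bounded from below is global. In a bounded domain, the initial data of global solutions form a closed set.

Theorem 1.1 follows from a local statement. A point $q\in\overline\Omega$ is a blow-up point if $u$ is unbounded in every neighborhood of $(q,T)$. Given $q$ and $\kappa\in\{0,\pm1\}$, set

$$
\phi=u-\frac{\kappa}{T-t},\qquad
\lambda(t)=\max\Big\{|x-q|:\ |x-q|\le\tfrac14\sqrt{T-t},\ \ |x-q|^2|\phi(x,t)|\ge\tfrac18\Big\},\tag{1.2}
$$

with $\lambda(t)=0$ if the set is empty. Thus $\lambda(t)$ is the radius of the region occupied by bubbles.

**Theorem 1.2.** *Let $u_0$ belong to $L^\infty(\Omega)$ or $L^3(\Omega)$, let $T<\infty$, and let $q$ be a blow-up point. Then $q\in\Omega$, and there is $\kappa\in\{\pm1\}$ such that*

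$$
(T-t)\,u\big(q+y\sqrt{T-t},t\big)\to\kappa\quad\text{as }t\to T,\tag{1.3}
$$

*locally uniformly for $y\ne0$. Furthermore, either (1.3) holds locally uniformly in all of $\mathbb R^6$, or*

$$
\sup_{t\le t'<T}\lambda(t')\ge(T-t)^{2+o(1)}.\tag{1.4}
$$

The nondegeneracy of blow-up found by Giga and Kohn [11] therefore holds in dimension six without a type I hypothesis. We do not claim that the exponent in (1.4) is optimal. For one bubble we determine the exact exponent.

**Theorem 1.3.** *In the setting of Theorem 1.2, suppose that there are $\iota\in\{\pm1\}$, $\Lambda(t)>0$ and $\xi(t)\in\mathbb R^6$ with $\Lambda+|\xi-q|=o(\sqrt{T-t})$ and*

$$
\int_{|x-q|<\sqrt{T-t}}\big|\nabla\big(u-\iota U_{\Lambda(t),\xi(t)}\big)\big|^2dx\to0\quad\text{as }t\to T.\tag{1.5}
$$

*Then $\iota=-\kappa$, $|\xi-q|=o(\Lambda)$, and $\Lambda(t)=(T-t)^{5/4+o(1)}$.*

Our method resembles the inner-outer gluing scheme of Musso, Sire, Wei, Zheng and Zhou [20]; see also [4, 5]. In that scheme the outer problem has a small Hardy type potential and is controlled by barriers. The inner problem imposes solvability conditions, which yield equations for the parameters. The scheme constructs solutions, whereas we analyze a given one. The use of gluing in this reverse direction is due to Wang and Wei [24].

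Here the inner profile is an unknown cluster of possibly sign-changing bubbles, so no nondegeneracy is available. To overcome this we borrow from Waldron's proof of long-time existence for the Yang–Mills flow in four dimensions [23]. Three ideas are his: an energy identity with weight $|x|^2$, a cut-off at an intermediate radius, and a bound on the weighted dissipation that loses only one logarithm. We have to carry them out for an energy density that has no sign, with no bound on the total energy, and in the presence of an ODE blow-up and of a boundary.

The argument has five steps. We describe them for $q=0$.

**Step 1. The approximation.** The limit (1.3) holds for some $\kappa\in\{0,\pm1\}$, and $\phi_t$ is square integrable in the region $|x|<\sqrt{T-t}$. The main task is to exclude $\kappa=0$. See Section 2.

**Step 2. The inner-outer decomposition.** If $\lambda$ vanishes near $T$, the singularity at $y=0$ is removable. Otherwise we construct in Section 3 a slowly varying scale $\mu>\lambda$, an outer amplitude $A$, and the matching radius $R=(\mu^2/A)^{1/4}$.

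**Step 3. The outer problem.** In Section 4, barriers give $|\phi|\lesssim\mu^2|x|^{-4}+A$. The function $A$ accounts for the tails left behind by the bubbles at earlier times.

**Step 4. The inner problem.** Let $\chi$ be a cut-off at radius $R$, and let $I=\int(|x|^2e(\phi)-2\phi^2)\chi$. This quantity plays the role of $\mu^2$. In Section 5, testing the equation with $x\cdot\nabla\phi+2\phi$ gives

$$
\dot I=\frac{4\kappa}{T-t}\int|\phi|\phi\,\chi+\mathcal R,\qquad \int^t\frac{|\mathcal R|}{\mu^2}=o(|\log\mu(t)|).
$$

**Step 5. Gluing.** In Section 6 we integrate this equation. For $\kappa=0$ it is incompatible with $\mu\to0$, and for $\kappa=\pm1$ it gives the rates.

## 2. The approximation near a blow-up point

### 2.1. Similarity variables

Fix a solution with $T<\infty$ and extend it by zero outside $\Omega$. On compact subintervals of $(0,T)$, both $u$ and $u_t$ are bounded in $C^{2,1}$ up to the boundary. We write $Q_r(x,t)=B_r(x)\times(t-r^2,t)$. Constants in $\lesssim$ and $\asymp$ may depend on $u$ and $\Omega$. By *parabolic estimates* we mean the interior and boundary $L^p$ and Schauder estimates, which are uniform under magnification of $\Omega$.

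If $v=0$ on $\partial\Omega$ and $X$ is a compactly supported vector field, integration by parts gives

$$
\int(\Delta v+|v|v)\,X\cdot\nabla v=\frac12\int_{\partial\Omega}(X\cdot\nu)|\nabla v|^2+\int\big(e(v)\operatorname{div}X-DX(\nabla v,\nabla v)\big),\tag{2.1}
$$

where $\nu$ is the outer normal.

For $q\in\overline\Omega$, $b\in[T/2,T]$ and $s\ge s_0:=-\log(T/4)$, set

$$
w(y,s)=(b-t)\,u\big(q+y\sqrt{b-t},t\big),\qquad t=b-e^{-s},\qquad\rho=e^{-|y|^2/4}.
$$

In $\Omega_s=e^{s/2}(\Omega-q)$ we have

$$
w_s=\rho^{-1}\operatorname{div}(\rho\nabla w)-w+|w|w.\tag{2.2}
$$

Define

$$
\mathcal E=\int\big(e(w)+\tfrac12w^2\big)\rho,\qquad P=\int|w|^3\rho,\qquad \mathcal B=\frac14\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2\rho .
$$

The identities of Giga and Kohn [10] read

$$
\frac{d\mathcal E}{ds}=-\int w_s^2\rho-\mathcal B,\qquad \frac12\frac d{ds}\int w^2\rho=-2\mathcal E+\frac13P.\tag{2.3}
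$$

Multiply the second one by $\zeta^3$, where $0\le\zeta\in C^1_c(s_0,\infty)$. Since $\int w^2\rho\lesssim P^{2/3}$, Young's inequality gives

$$
\int\zeta^3P\,ds\le12\int\zeta^3\mathcal E\,ds+C\int|\zeta'|^3ds.\tag{2.4}
$$

If $\Omega$ is bounded, the same computation applies to $\frac12\frac d{dt}\int u^2=-2E(u)+\frac13\int|u|^3$. Take $\zeta$ supported in $(t,T')$ and recall that $E(u)$ is nonincreasing. We find that any solution defined on $(0,T')$ satisfies

$$
E(u(t))\ge-C_\Omega(T'-t)^{-3}.\tag{2.5}
$$

Versions of the next two lemmas appear in [2, 10, 17, 18, 24]. We include proofs of the forms we need.

**Lemma 2.1.** *Uniformly in $q$ and $b$,*

$$
\int_{s_0}^\infty\Big(\int w_s^2\rho+|\mathcal B|\Big)ds\lesssim1,\qquad \mathcal E(s')\le\mathcal E(s)+Ce^{-s/2}\quad\text{for }s'\ge s\ge s_0.\tag{2.6}
$$

*Moreover, for $x\in\mathbb R^6$, $t\ge7T/8$ and $r^2\le T-t$,*

$$
\iint_{Q_r(x,t)}\big(|\nabla u|^2+r^{-2}u^2\big)\lesssim r^2.\tag{2.7}
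$$

*Proof.* Put $s_j=s_0+j$ and

$$
M_j=\sup_{q,b}\int_{s_j}^{s_{j+1}}\!\!\int\big(w_s^2+|\nabla w|^2+w^2+|w|^3\big)\rho .
$$

Let $r^2=e^{-s_j}$. Choosing $q\in\overline\Omega\cap B_{2r}(x)$, we obtain for every $x$

$$
\int_{b-r^2}^{b-r^2/e}\!\!\int_{B_{2r}(x)}\big(u_t^2+r^{-2}|\nabla u|^2+r^{-2}|u|^3\big)\lesssim M_j .
$$

Apply (2.1) with $X$ equal to a cut-off on $B_{2r}(x)$ times a smooth extension of $\nu$. Over the same time interval, the integral of $|\nabla u|^2$ on $\partial\Omega\cap B_r(x)$ is then $O(rM_j)$. Now

$$
\mathcal B\,ds=\frac{dt}{4(b-t)}\int_{\partial\Omega}((x-q)\cdot\nu)|\nabla u|^2\rho ,
$$

and $(x-q)\cdot\nu\ge-C|x-q|^2$ by the exterior ball condition. Summing over balls of radius $r$ and using the decay of $\rho$, we get $\int_{s_j}^{s_{j+1}}\mathcal B_-\lesssim e^{-j/2}M_j$.

Let $\Sigma_j=\sum_{i\le j}e^{-i/2}M_i$ if $\Omega$ is bounded, and $\Sigma_j=0$ otherwise. By (2.3), $\mathcal E(s')\le\mathcal E(s)+C\Sigma_{j+1}$ for $s\le s'\le s_{j+2}$. We have $\mathcal E(s_0)\le C$, and (2.4) shows that $\mathcal E\ge-C$ somewhere in $(s_{j+1},s_{j+2})$. Hence

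$$
\sup_{[s_0,s_{j+2}]}\mathcal E_++\int_{s_0}^{s_{j+1}}\Big(\int w_s^2\rho+|\mathcal B|\Big)ds\lesssim1+\Sigma_{j+1}.
$$

Using (2.4) with $\zeta=1$ on $[s_j,s_{j+1}]$, and then the definition of $\mathcal E$, we arrive at

$$
M_j\lesssim1+\Sigma_{j+1}\qquad(j\ge1).\tag{2.8}
$$

Clearly $M_0<\infty$.

We claim that $M_j\lesssim1$. For $\Omega=\mathbb R^6$ this is (2.8). For bounded $\Omega$, (2.5) shows that $\int_{T/4}^t\int u_t^2$, and hence $\int u(t)^2$, is $O((T-t)^{-3})$. The identity preceding (2.5) gives the same bound for $\int_{T/4}^t\int(|u|^3+|\nabla u|^2)$. Therefore $M_j\lesssim e^{5j}$.

By (2.8), a bound $M_j\lesssim e^{\gamma j}$ implies the same bound with $\gamma$ replaced by $\max(\gamma-\frac12,\frac14)$. After finitely many steps $\gamma=\frac14$. Then $\Sigma_j$ is bounded, and the claim follows.

This proves (2.6). For (2.7), take $b=t+r^2$ and $q\in\overline\Omega\cap B_r(x)$. ∎

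### 2.2. A regularity criterion

**Lemma 2.2.** *There are $K_0\ge1$ and $\varepsilon_0,r_0>0$ with the following property. If $x_0\in\mathbb R^6$, $r\le r_0$, $T-r_0^2\le t_0\le T$ and*

$$
\int_{t_0-8r^2}^{t_0-4r^2}\!\!\int_{B_{K_0r}(x_0)}\big(|\nabla u|^2+r^{-2}u^2\big)\le\varepsilon_0r^2,\tag{2.9}
$$

*then $|u|\lesssim r^{-2}$ in $Q_{r/2}(x_0,t_0)$.*

*Proof.* Let $(q,b)\in\overline{Q_r(x_0,t_0)}$ with $q\in\overline\Omega$. At the times appearing in (2.9),

$$
\mathcal E\le\int\big(|\nabla u|^2+r^{-2}u^2\big)e^{-|x-q|^2/32r^2}dx .
$$

Average in time, use (2.7) outside $B_{K_0r}(x_0)$, and then apply (2.6). This gives

$$
\mathcal E(s)\le\delta:=C(\varepsilon_0+e^{-K_0}+r_0)\quad\text{for }s\ge-\log r^2 .
$$

Let $k=\delta^{-1/3}$. In (2.4), take $\zeta=1$ on $[s,s+1]$, with support in $(s-k,s+1+k)$. Then

$$
\int_s^{s+1}P\lesssim\delta k+k^{-2}=2\delta^{2/3}\quad\text{for }s\ge k-\log r^2.\tag{2.10}
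$$

Put $d(x,t)=r-\max(|x-x_0|,\sqrt{t_0-t})$. Given $t_1<t_0$, let $(q,b)$ maximize $d^2|u|$ on $\overline{Q_r(x_0,t_0)}\cap\{t\le t_1\}$. Suppose that the maximum exceeds $4e^{2k}$, and write $|u(q,b)|=\varrho^{-2}$.

Then $\varrho\le\frac12e^{-k}d(q,b)$, so $|u|\le4\varrho^{-2}$ in $Q_\varrho(q,b)$. By parabolic estimates, $|u|\ge\frac12\varrho^{-2}$ in $Q_{c\varrho}(q,b)$, where $c\in(0,1)$ depends only on $\Omega$. For $s=-\log(c\varrho)^2$ this contradicts (2.10), provided $\delta$ is small. Hence $d^2|u|\le4e^{2k}$. ∎

### 2.3. The approximation and its error

From now on we fix $q\in\overline\Omega$, take $b=T$, and translate so that $(q,T)=(0,0)$. All statements concern $t<0$ close to $0$, and $o(\cdot)$ refers to $t\to0$.

For $\kappa\in\{0,\pm1\}$, the function $\kappa/|t|$ solves the equation. So $\phi=u-\kappa/|t|$ satisfies

$$
\phi_t=N+h,\qquad N:=\Delta\phi+|\phi|\phi,\qquad h:=|u|u-|\phi|\phi-\kappa t^{-2}.
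$$

Checking the possible signs of $\phi$ and $\kappa$, one finds

$$
|h|\le\frac{2|\phi|}{|t|},\qquad\Big|h-\frac{2\kappa|\phi|}{|t|}\Big|\le\frac4{|t|}\min\Big(\frac1{|t|},|\phi|\Big).\tag{2.11}
$$

**Proposition 2.1.** *There is $\kappa\in\{0,\pm1\}$, equal to $0$ if $0\in\partial\Omega$, such that $w(\cdot,s)\to\kappa$ locally uniformly in $\mathbb R^6\setminus\{0\}$. The function*

$$
\mathcal D(t)=\int_{|x|<\sqrt{|t|}}(\phi_t^2+h^2)\,dx
$$

*is integrable up to $t=0$.*

*Proof.* We use the Pohozaev computation of [9]. Let $G,Y$ be the integrals of $|\nabla w|^2,w^2$ against $\rho$. Let $G_2,Y_2,P_2$ be the integrals of $|\nabla w|^2,w^2,|w|^3$ against $|y|^2\rho$. From (2.2),

$$
\begin{aligned}
\int w_sw\rho&=P-G-Y,\\
\int w_sw|y|^2\rho&=P_2-G_2+6Y-\tfrac32Y_2,\\
\int w_s(y\cdot\nabla w)\rho&=2\mathcal B+2G+3Y-2P-\tfrac14G_2-\tfrac14Y_2+\tfrac16P_2 .
\end{aligned}
$$

Combining these with coefficients $2$, $-\frac16$ and $1$ yields

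$$
\frac1{12}G_2=2\mathcal B-\int w_s(y\cdot\nabla w)\rho-\frac d{ds}\Big(Y-\frac1{12}Y_2\Big).
$$

By (2.7), $Y+Y_2$ is bounded along a sequence $s\to\infty$. Young's inequality and (2.6) now give $\int_{s_0}^\infty G_2\,ds<\infty$.

For any sequence $\sigma_k\to\infty$, the functions $w_k=w(\cdot,\sigma_k+\cdot)$ are bounded in $H^1_{loc}(\mathbb R^6\times\mathbb R)$. Both $\partial_sw_k$ and $|y|\nabla w_k$ tend to zero in $L^2_{loc}$. A subsequence therefore converges in $L^2_{loc}$ to a constant $\kappa$.

Near a point with $y\ne0$, take $r=\delta\sqrt{|t_0|}$ in (2.9), with $\delta$ small. The left side is at most $(C\kappa^2\delta^4+o(1))r^2$. By Lemma 2.2 and parabolic estimates, the convergence is locally uniform in $\{y\ne0\}$.

If $0\in\partial\Omega$, then $\kappa=0$, since $w$ vanishes outside $\Omega_s$. Otherwise (2.2) gives $|\kappa|\kappa=\kappa$. The possible limits are isolated, so by continuity $\kappa$ does not depend on the sequence.

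Since

$$
\mathcal D\,dt\lesssim\int_{B_1}\big(w_s^2+|y|^2|\nabla w|^2+(w-\kappa)^2\big)dy\,ds,
$$

it remains to treat the last term. Let $\bar w=\int w\eta$, where $0\le\eta\in C_c^\infty(B_1\setminus\overline B_{1/2})$ and $\int\eta=1$. Apply the identity $6\int_{B_1}g^2=\int_{\partial B_1}g^2-2\int_{B_1}g\,y\cdot\nabla g$ to $g=w-\bar w$. With the Poincaré and trace inequalities on the annulus, it gives $\|w-\bar w\|^2_{L^2(B_1)}\lesssim G_2$.

If $0\in\partial\Omega$, choose $\eta$ supported outside $\Omega_s$ for large $s$, so that $\bar w=\kappa=0$. Otherwise, testing (2.2) with $\eta$ gives

$$
\big||\bar w|\bar w-\bar w\big|^2\lesssim\int w_s^2\rho+G_2 .
$$

As $\bar w\to\kappa$ and $\kappa$ is a simple zero of $|z|z-z$, the same bound holds for $|\bar w-\kappa|^2$. It is integrable in $s$. ∎

Below we work only in $|x|\le\sqrt{|t|}$. There $\phi$ vanishes on $\partial\Omega$, because this region does not meet $\partial\Omega$ when $\kappa\ne0$. Estimate (2.7) also holds for $\phi$.

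## 3. The inner-outer decomposition

Let $\lambda$ be defined by (1.2), and write $r=|x|$. The function $\lambda$ is upper semicontinuous, and $\lambda(t)=o(\sqrt{|t|})$ by Proposition 2.1. By (2.11),

$$
|\phi_t-\Delta\phi|\le\frac{|\phi|}{4r^2}\quad\text{for }x\in\Omega,\ \ \lambda(t)<r\le\tfrac14\sqrt{|t|}.\tag{3.1}
$$

### 3.1. Barriers and a removable singularity

**Lemma 3.1.** *If $0\le\gamma\le\frac32$, $S(t)\ge0$ and $\dot S\le1$, then $\Psi=r^{-1/2}(r^2+S)^{-\gamma}$ satisfies $\Psi_t-\Delta\Psi\ge\Psi/(4r^2)$.*

*Consequently, if $\lambda\le\ell$ on $(t_1,0)$ and $d\le\frac18\sqrt{|t_1|}$, then*

$$
r^2|\phi|\le\Big(\frac\ell r\Big)^{3/2}+\Big(\frac{r^2}{r^2+t-t_1}\Big)^{3/4}\quad\text{for }\ell<r\le d,\ \ t_1\le t\le t_1+d^2.\tag{3.2}
$$

*Proof.* With $z=r^2/(r^2+S)$ we have

$$
\frac{r^2\Delta\Psi}\Psi=\Big(\frac32-2\gamma z\Big)^2-4-4\gamma z(1-z)\le-\frac74,\qquad\frac{r^2\Psi_t}\Psi=-\gamma z\dot S\ge-\frac32 .
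$$

This proves the first assertion. In particular, the right side of (3.2) divided by $r^2$ is a supersolution. On the parabolic boundary that right side exceeds $\frac18$, while $r^2|\phi|\le\frac18$. The maximum principle gives (3.2) for $\ell>0$, and the case $\ell=0$ follows in the limit. ∎

**Lemma 3.2.** *If $\lambda$ vanishes near $t=0$, then $w\to\kappa$ locally uniformly in $\mathbb R^6$ and $\nabla w\to0$ in $L^2_{loc}$. If also $\kappa=0$, then $0$ is not a blow-up point.*

*Proof.* By (3.2) with $\ell=0$ and parabolic estimates, $|w-\kappa|+|y||\nabla w|\lesssim|y|^{-1/2}$ near $y=0$. Hence (2.9) holds at $(0,t_0)$, with radius a small fixed multiple of $\sqrt{|t_0|}$. So $w$ is bounded near $y=0$, and the convergence follows from Proposition 2.1 and parabolic estimates. If $\kappa=0$, then (2.9) holds at $(0,0)$ for all small radii. ∎

**In the rest of Section 3 and in Sections 4 and 5, we assume that $\lambda(t)>0$ along a sequence $t\to0$.**

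### 3.2. The inner scale varies slowly

For a test function $\psi$ supported in $r<\sqrt{|t|}$, integration by parts gives

$$
\int N\phi\psi=\int(|\phi|^3-|\nabla\phi|^2)\psi+\frac12\int\phi^2\Delta\psi,\tag{3.3}
$$

$$
\frac d{dt}\int e(\phi)\psi=-\int N\phi_t\psi-\int\phi_t\nabla\psi\cdot\nabla\phi+\int e(\phi)\psi_t.\tag{3.4}
$$

**Lemma 3.3.** *There is $c_0>0$ such that, whenever $t$ is close to $0$ and $\ell=\lambda(t)>0$,*

$$
\int_{t-\ell^2}^t\int_{\ell/2<r<2\ell}\big(|\nabla\phi|^2+\ell^{-2}\phi^2\big)\ge c_0\ell^2 .
$$

*Proof.* Otherwise there are times $\bar t_k\to0$ such that, with $\ell_k=\lambda(\bar t_k)$, the functions $u_k(x,t)=\ell_k^2u(\ell_kx,\bar t_k+\ell_k^2t)$ and their gradients tend to zero in $L^2(\{\frac12<r<2\}\times(-1,0))$. Here we used $\ell_k^2/|\bar t_k|\to0$.

By (1.2) there are unit vectors $x_k$ with $|u_k(x_k,0)|\ge\frac18-o(1)$. Lemma 2.2, with radius $\ell_k/(3K_0)$, bounds $u_k$ in a backward cylinder of fixed size at $(x_k,0)$. Parabolic estimates then give $u_k(x_k,0)\to0$, a contradiction. ∎

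**Proposition 3.1.** *There is $\theta\in(0,\frac18)$ with the following property. Put*

$$
\lambda_j=\theta^j,\qquad t_j=\max\{t<0:\lambda(t)\ge\lambda_j\},\qquad\tau_j=t_{j+1}-t_j .
$$

*Then for some $j_0$ and all $j\ge j_0$ we have $\lambda_j\le\lambda(t_j)<\lambda_{j-1}$ and $\tau_j>0$. Moreover,*

$$
\sum_{j\ge j_0}\frac{\lambda_j^2}{\tau_j}<\infty.\tag{3.5}
$$

*Proof.* For large $j$ the times $t_j$ are well defined, and they tend to $0$. Fix such a $j$ and set

$$
\ell=\lambda(t_j),\qquad t'=\max\{t:\lambda(t)\ge\theta\ell\}\in[t_j,t_{j+1}],\qquad t''=t'+\theta^{-2}\ell^2 .
$$

Since $\theta\ell\le\lambda(t')$, we have $\ell^2=o(|t'|)$ as $j\to\infty$. Thus $t''<0$ and $\ell^2=o(|t''|)$. Let $\mathcal A_j=\{\ell/4<r<4\ell\}$ and

$$
\delta_j=\int_{t_j-\ell^2}^{t''}\int_{\mathcal A_j}(\phi_t^2+h^2).
$$

By Proposition 2.1, $\delta_j\to0$.

Take a cut-off $\eta=\eta_0(r/\ell)$ supported in $\mathcal A_j$ and equal to $1$ for $\ell/2\le r\le2\ell$. Define

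$$
F(t)=\int e(\phi)\eta+C_1\ell^{-2}\int_{\mathcal A_j}\phi^2 .
$$

For a suitable absolute constant $C_1$, identity (3.3) gives

$$
F+\frac13\int N\phi\eta\ge\frac16\int\big(|\nabla\phi|^2+\ell^{-2}\phi^2\big)\eta .
$$

By (2.7), the mean of $\int|N\phi|\eta$ over $[t_j-\ell^2,t_j]$ is $O(\delta_j^{1/2})$. So by Lemma 3.3, $F\ge c_0/8$ at some time in this interval.

Next apply (3.2) from time $t'$, with inner radius $\theta\ell$ and $d=\ell/\theta$. It gives $\ell^2|\phi|\le C\theta^{3/2}$ for $\ell/8\le r\le8\ell$ and $t''-\ell^2\le t\le t''$. By parabolic estimates, $F(t'')\le C\theta^3$, with $C$ independent of $\theta$. We fix $\theta$ so that $F(t'')\le c_0/16$.

From (3.4), (2.7) and the Cauchy–Schwarz inequality,

$$
\frac{c_0}{16}\le\int_{t_j-\ell^2}^{t''}|\dot F|\lesssim\delta_j+\frac{\delta_j^{1/2}}\ell\big(t'-t_j+\theta^{-2}\ell^2\big)^{1/2}.
$$

For large $j$ this implies $\ell^2\lesssim\delta_j(t'-t_j)$. In particular $t'>t_j$, and so $\theta\ell\le\lambda(t')<\lambda_j$. Hence $\lambda_j\le\ell<\lambda_{j-1}$, and the annuli $\mathcal A_j$ have bounded overlap. We conclude that

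$$
\sum_j\frac{\lambda_j^2}{\tau_j}\lesssim\sum_j\delta_j\lesssim\int\mathcal D\,dt<\infty.\qquad∎
$$

### 3.3. Choice of the parameters

Let $\mu$ be the continuous function that is affine on each $[t_j,t_{j+1}]$ and satisfies $\mu(t_j)=\lambda_{j-1}$. It is decreasing, and $\lambda<\mu$. On $[t_j,t_{j+1}]$ we have $\mu\lesssim\lambda(t_{j+1})$, so $\mu=o(\sqrt{|t|})$.

By Proposition 2.1 we can choose a smooth positive function $\omega(t)$, tending to zero so slowly that

$$
|\dot\omega|\le\frac\omega{4|t|},\qquad\mu\le\omega\sqrt{|t|},\qquad|\phi|\le\frac\omega{|t|}\ \ \text{for }\omega\sqrt{|t|}\le r\le\sqrt{|t|}.\tag{3.6}
$$

Increasing $j_0$, we assume $\omega<\frac14$ on $[t_{j_0},0)$. Define

$$
\sigma_i(t)=\tau_i+|t-t_i|,\qquad A=\frac\omega{|t|}+\sum_{i\ge j_0}\frac{\lambda_i^2}{\sigma_i^2},\qquad R=\Big(\frac{\mu^2}A\Big)^{1/4}.
$$

**Lemma 3.4.** *The function $A-\omega/|t|$ is integrable up to $t=0$. Moreover,*

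$$
\mu=o(R),\qquad R=o(\sqrt{|t|}),\qquad\frac{|\dot\mu|}\mu+\frac{|\dot R|}R\lesssim\frac1{R^2}.\tag{3.7}
$$

*Proof.* The first assertion follows from (3.5), since $\int_{\mathbb R}\sigma_i^{-2}dt=2/\tau_i$.

Let $t\in[t_j,t_{j+1}]$. For $i>j$ we have $\sigma_i=t_{i+1}-t\ge\sigma_{j+1}\ge\tau_{j+1}$. Hence

$$
\frac{\mu^4}{R^4}=\mu^2A\lesssim\omega^3+\sum_{j_0\le i\le j+1}\theta^{2(j-i)}\Big(\frac{\lambda_i^2}{\tau_i}\Big)^2\to0 .
$$

Also $R^4\le\mu^2|t|/\omega\le\omega t^2$.

For $i\le j+1$ we have $R^2\le\mu\sigma_i/\lambda_i\lesssim\sigma_i$, and therefore $R^2\lesssim\sigma_i$ for all $i$. This gives $|\dot A|\lesssim A/R^2$. Finally, $|\dot\mu|/\mu\lesssim1/\tau_j\le2/\sigma_j\lesssim R^{-2}$. ∎

## 4. The outer problem

The barriers of Lemma 3.1 do not give the exact decay $r^{-4}$ of a bubble. In dimension six no loss can be afforded, so we improve them by a second comparison.

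### 4.1. The model problem

**Lemma 4.1.** *Let $S_i=\lambda_i^2+(t-t_i)_+$ and*

$$
f_i=\lambda_i^{5/2}r^{-3/2}(r^2+S_i)^{-5/2},\qquad V_i(\cdot,t)=\int_{-\infty}^te^{(t-t')\Delta}f_i(\cdot,t')\,dt',
$$

*where $e^{t\Delta}$ is the heat semigroup of $\mathbb R^6$. Then $V_i\lesssim\lambda_i^2(r^2+S_i)^{-2}$. For $t\le t_i$ the reverse inequality also holds.*

*Proof.* By scaling and translation, take $\lambda_i=1$ and $t_i=0$. For $t\le0$, $V_i$ is the Newtonian potential of a positive radial function that is $O(r^{-3/2})$ at zero and $O(r^{-13/2})$ at infinity. Hence $V_i\asymp(1+r^2)^{-2}$. The upper bound persists for $t>0$, because $f_i$ is nonincreasing in time.

It remains to show that $V_i\lesssim t^{-2}$ for $t\ge1$. Since $\|f_i(\cdot,t')\|_{L^1}\lesssim1$, the times $t'<t/2$ contribute at most $C\int_{-\infty}^{t/2}(t-t')^{-3}dt'\lesssim t^{-2}$. The remaining times contribute at most the Newtonian potential of $f_i(\cdot,t/2)$, which is $O(t^{-9/4})$. ∎

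### 4.2. The outer estimate

**Proposition 4.1.** *For $2\mu\le r\le4R$ we have*

$$
|\phi|+r|\nabla\phi|+r^2(|\phi_t|+|h|)\lesssim\frac{\mu^2}{r^4}.\tag{4.1}
$$

*Proof.* We work in $\mathcal N=\{t\ge t_{j_0},\ \mu\le r\le\frac14\sqrt{|t|}\}$, where (3.1) holds. Put $p_i=\lambda_ir/(r^2+S_i)$.

By Lemma 3.1, each $r^{-2}p_i^{3/2}$ is a supersolution for the potential $1/(4r^2)$. So is $\omega|t|^{-3/4}r^{-1/2}$, because $\omega|t|^{-3/4}$ is increasing. On the inner boundary, for $t\in[t_j,t_{j+1}]$, we have $p_{j+1}\gtrsim1$. On the outer boundary, $|\phi|\le\omega/|t|$. At $t=t_{j_0}$ the function $\phi$ is bounded. The maximum principle gives

$$
|\phi|\lesssim\omega|t|^{-3/4}r^{-1/2}+r^{-2}\sum_{i\ge j_0}p_i^{3/2}\quad\text{in }\mathcal N .
$$

Since $p_i\le\min(\lambda_i/r,r/\lambda_i)$, we have $\sum p_i^{1/2}\lesssim1$. By the Cauchy–Schwarz inequality,

$$
r^{-4}\Big(\sum p_i^{3/2}\Big)^2\lesssim r^{-4}\sum p_i^{5/2}=\sum f_i .
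$$

By (2.11) and (3.6), $|h|\le\phi^2+t^{-2}$ for $r\le\omega\sqrt{|t|}$, and $|h|\le2\omega t^{-2}$ elsewhere in $\mathcal N$. Altogether,

$$
|\phi_t-\Delta\phi|\lesssim\omega|t|^{-3/2}r^{-1}+\sum f_i\quad\text{in }\mathcal N .
$$

The function $V_*=\omega(|t|^{-1}-r|t|^{-3/2})$ is comparable to $\omega/|t|$ in $\mathcal N$. It satisfies $-\Delta V_*=5\omega|t|^{-3/2}r^{-1}$, and $\partial_tV_*\ge0$ there by (3.6). On the inner boundary, Lemma 4.1 gives $V_{j+1}\gtrsim\mu^{-2}$ for $t\in[t_j,t_{j+1}]$. A second comparison therefore yields $|\phi|\lesssim V_*+\sum V_i$.

Let $t\in[t_j,t_{j+1}]$. The terms with $i\ge j$ add up to $O(\mu^2r^{-4})$. For $i<j$ we have $\sigma_i\le2(t-t_i)$, so $V_i\lesssim\lambda_i^2/\sigma_i^2$. Thus

$$
|\phi|\lesssim\mu^2r^{-4}+A=\mu^2(r^{-4}+R^{-4})\quad\text{in }\mathcal N .
$$

By (3.7), there is $c>0$ such that for $2\mu\le r\le4R$ the cylinder $Q_{cr}(x,t)$ lies in $\mathcal N$, and $\mu,R$ vary on it by a bounded factor. There $\phi_t=\Delta\phi+V\phi$, with

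$$
V=2\int_0^1\Big|\frac{\kappa}{|t|}+\tau\phi\Big|\,d\tau=O(r^{-2}).
$$

The $L^p$ estimates, followed by the Schauder estimates, give (4.1). ∎

## 5. The inner problem

Let $\chi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi=\chi_0(r/R(t))$ and

$$
I=\int\big(r^2e(\phi)-2\phi^2\big)\chi,\qquad H=\int\big(r^2|\nabla\phi|^2+\phi^2\big)\chi,\qquad W=\int r^2(\phi_t^2+h^2)\chi .
$$

Write $\langle g\rangle(t)$ for the mean of $g$ over $[t-\mu(t)^2,t]$. By (3.7), $\mu$, $R$ and $|t|$ vary by a factor $1+o(1)$ on this interval. Using (2.7) in $B_{3\mu}$ and (4.1) outside it, we get

$$
\langle H\rangle\lesssim\mu^2.\tag{5.1}
$$

Fix $t_*<0$ close to $0$. We call a function $g(t)$ *negligible* if

$$
\int_{t_*}^t\frac{|g|}{\mu^2}\,dt'=o(|\log\mu(t)|).
$$

Note that $|\log|t||\le2|\log\mu|$. The following functions are negligible.

- The function $\mu^2A$, by Lemma 3.4.
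- The function $\mu^2|\log\mu|\mathcal D$, by dominated convergence, since $\mathcal D$ is integrable and $\mu$ decreases to zero.
- Any function $g/|t|$ with $\langle|g|\rangle=o(\mu^2)$. To see this, cut $[t_*,t]$ into intervals $[t'-\mu(t')^2,t']$ and compare on each of them with the integral of $1/|t|$.

### 5.1. The linear estimate

**Proposition 5.1.** *The function $W$ is negligible.*

*Proof.* By (2.11), (3.7) and (5.1), the term $\int r^2h^2\chi\lesssim R^2t^{-2}H$ is negligible. The function $v=\phi_t$ vanishes on $\partial\Omega$ and solves

$$
v_t=\Delta v+2|u|v+\tilde h,\qquad|\tilde h|\le2t^{-2}|\phi| .
$$

Let primes denote $r\partial_r$. Then $z=r^4v$ satisfies

$$
r^2z_t=z''-4z'+\Delta_{S^5}z+2r^2|u|z+r^6\tilde h .
$$

Multiply by $gz$, where $g(r,t)\ge0$ is supported in an annulus, and integrate against $\frac{dr}r$ and over $S^5$. Dropping the gradient terms, we obtain

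$$
\frac12\frac d{dt}\int r^4gv^2\le\int\Big(\frac12g''+2g'+2r^2|u|g+\frac12r^2g_t\Big)r^2v^2+\int r^4g|v\tilde h|.\tag{5.2}
$$

For $K\ge2$, let

$$
\eta=\chi_0\Big(\frac r{2R}\Big)\Big(1-\chi_0\Big(\frac r{K\mu}\Big)\Big),\qquad L=\log\frac{8R}r,\qquad g_0=L\Big(1+\frac\mu r\Big).
$$

We take $g=\mu^{-2}\eta g_0$. On the support of $\eta$, a direct computation and (4.1) give

$$
\frac12g_0''+2g_0'=-2-\frac\mu r-\frac32L\frac\mu r,\qquad 2r^2|u|g_0\le C_2L\Big(\frac{\mu^2}{r^2}+\frac{r^2}{R^2}\Big).
$$

Fix $K\ge C_2$, so that the term $C_2L\mu^2/r^2$ is absorbed.

By (3.7), $\mu^2r^2|g_t|\lesssim Lr^2/R^2\lesssim r/R$. The terms with spatial derivatives of $\eta$ are $O(\mu^{-2}|\log\mu|)$ on $K\mu\le r\le2K\mu$, and $O(\mu^{-2})$ on $2R\le r\le4R$. For the source term,

$$
\mu^2\int r^4g|v\tilde h|\le\frac12\int\eta r^2v^2+Ct^{-4}\int\eta L^2r^6\phi^2 .
$$

The last term is $O(\mu^4R^4t^{-4})=O(\mu^2A)$. Therefore

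$$
\frac{\mu^2}2\frac d{dt}\int r^4gv^2\le\int_{B_{4R}}\Big(-\frac32\eta+\frac{Cr}R\Big)r^2v^2+C\mu^2|\log\mu|\mathcal D+C\mu^2A .
$$

For a small $c>0$ we have $Cr/R\le\frac12$ when $r\le cR$. By (4.1),

$$
\int_{cR<r<4R}r^2v^2\lesssim\mu^4R^{-4}=\mu^2A .
$$

Also $\int_{B_{2K\mu}}r^2v^2\lesssim\mu^2\mathcal D$. It follows that

$$
\frac12\frac d{dt}\int r^4gv^2+\frac1{\mu^2}\int_{B_{2R}}r^2v^2\lesssim A+|\log\mu|\mathcal D .
$$

Integrating from $t_*$ completes the proof. ∎

### 5.2. The solvability condition

**Proposition 5.2.** *We have*

$$
\dot I=\frac{4\kappa}{|t|}\int|\phi|\phi\,\chi+\mathcal R,\qquad|\mathcal R|\lesssim W+\mu^2A+o(1)\frac{H+\mu^2}{|t|}.\tag{5.3}
$$

*In particular $\mathcal R$ is negligible. If $0\in\Omega$, the upper bound for $\mathcal R$ holds without the term $W$.*

*Proof.* By (4.1) and (3.7), each term below that contains a derivative of $\chi$ is $O(\mu^4R^{-4})=O(\mu^2A)$. With $Z=x\cdot\nabla\phi+2\phi$, identity (3.4) gives

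$$
\dot I=-\int r^2N\phi_t\chi-2\int NZ\chi-2\int hZ\chi+O(\mu^2A).
$$

*The first term.* It is $O(W)$. Since $-N\phi_t\le h^2$, it is also bounded above by $CR^2t^{-2}H=o(1)H/|t|$.

*The second term.* Let $X$ be a smooth vector field with $X(0)=0$ and $DX+DX^T=2\alpha\,\mathrm{Id}$, where $\alpha$ is affine. Add (2.1) for the field $\chi X$ and (3.3) for $\psi=2\alpha\chi$. The interior terms without derivatives of $\chi$ cancel, leaving

$$
\int N(X\cdot\nabla\phi+2\alpha\phi)\chi=\frac12\int_{\partial\Omega}(X\cdot\nu)|\nabla\phi|^2\chi+O(\mu^2A).\tag{5.4}
$$

Take $X=x$. If $0\in\Omega$, we obtain $\int NZ\chi=O(\mu^2A)$.

If $0\in\partial\Omega$, then $|x\cdot\nu|\lesssim r^2$ on $\partial\Omega$. We use (5.4) again, with

$$
X=r^2\nu(0)-2(x\cdot\nu(0))x,\qquad\alpha=-2x\cdot\nu(0).
$$

This field satisfies $X\cdot\nu\ge\frac12r^2$ on $\partial\Omega$ near $0$. Hence

$$
\Big|\int NZ\chi\Big|\lesssim\int_{\partial\Omega}r^2|\nabla\phi|^2\chi+\mu^2A\lesssim W+H+\mu^2A,
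$$

which is allowed in (5.3).

*The third term.* Splitting at $r=\mu^{1/2}|t|^{1/4}$ and using (4.1), we find

$$
\int_{B_{2R}}\min(|t|^{-1},|\phi|)^2\lesssim\mu^3|t|^{-1/2}=o(\mu^2).
$$

So (2.11) gives

$$
\Big\|h-\frac{2\kappa|\phi|}{|t|}\Big\|_{L^2(B_{2R})}=\frac{o(\mu)}{|t|}.\tag{5.5}
$$

Finally, $\int Z^2\chi\lesssim H$, and

$$
\int|\phi|Z\chi=\int\Big(\frac12x\cdot\nabla(|\phi|\phi)+2|\phi|\phi\Big)\chi=-\int|\phi|\phi\,\chi+O(\mu^4R^{-2}).
$$

Collecting the three terms proves (5.3). ∎

### 5.3. The weighted energy and the scale

**Lemma 5.1.** *There is $\mathcal R_1\ge0$ with $\langle\mathcal R_1\rangle=o(\mu^2)$ such that*

$$
\int\phi^2\chi\le I+\mathcal R_1.\tag{5.6}
$$

*Moreover, $I\lesssim\mu^2$, and $I(t_j)\gtrsim\mu(t_j)^2$ for large $j$.*

*Proof.* Take $\psi=r^2\chi$ in (3.3). Eliminating either the cubic term or the gradient term from $I$, we get

$$
I=\frac16\int r^2|\nabla\phi|^2\chi+O(\mathcal R_0)=\frac16\int r^2|\phi|^3\chi+\int\phi^2\chi+O(\mathcal R_0),\tag{5.7}
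$$

where $\mathcal R_0=\int r^2|N\phi|\chi+\mu^4R^{-2}$.

Let $\delta(t)=\int_{t-\mu^2}^t\mathcal D=o(1)$. Split the integrals at $r=K\mu$, with $K\ge3$ arbitrary. By (2.7) inside and (4.1) outside,

$$
\langle\mathcal R_0\rangle\lesssim\mu^2\big(K^4\delta^{1/2}+K^{-2}+o(1)\big),\qquad\langle W\rangle\lesssim K^2\delta+K^{-4}.
$$

Thus $\langle\mathcal R_0\rangle=o(\mu^2)$ and $\langle W\rangle=o(1)$. This proves (5.6) with $\mathcal R_1=C\mathcal R_0$.

By (5.1) and (5.3) we also get $\langle|\dot I|\rangle=o(1)$, and so $I=\langle I\rangle+o(\mu^2)$. Averaging (5.7) now gives

$$
\tfrac17\langle H\rangle-o(\mu^2)\le I\le\tfrac16\langle H\rangle+o(\mu^2).
$$

The upper bound for $I$ follows from (5.1). At $t=t_j$ we have $\theta\mu\le\lambda<\mu$, so Lemma 3.3 gives $\langle H\rangle\gtrsim\mu^2$. ∎

## 6. Gluing: proofs of the theorems

Under the assumption of Sections 3–5, set $J(t)=\sup_{t\le t'<0}I(t')$. By Lemma 5.1, $J\asymp\mu^2$.

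**Lemma 6.1.** *Suppose that, for a constant $\gamma\ge0$,*

$$
\kappa\int|\phi|\phi\,\chi\ge-\gamma J-\mathcal R_1-o(\mu^2).
$$

*Then $\gamma>0$ and $\mu\ge|t|^{2\gamma+o(1)}$.*

*Proof.* The function $J$ is locally Lipschitz. For almost every $t$, either $\dot J=0$ or $\dot J=\dot I$. By Proposition 5.2, $-\dot J\le4\gamma J/|t|+g$ with $g$ negligible. Dividing by $J$ and integrating, we obtain

$$
2|\log\mu(t)|\le4\gamma\big|\log|t|\big|+o(|\log\mu(t)|).
$$

Since $\mu\to0$, both assertions follow. ∎

*Proof of Theorem 1.2.* Let $\kappa$ be given by Proposition 2.1. If $\lambda$ vanishes near $t=0$, Lemma 3.2 gives $\kappa\ne0$ and the first alternative.

Otherwise, by (5.6), Lemma 6.1 applies with $\gamma=|\kappa|$. Hence $\kappa\ne0$ and $\mu\ge|t|^{2+o(1)}$. This proves (1.4), because $\lambda(t_{j+1})\gtrsim\mu(t)$ for $t\in[t_j,t_{j+1}]$.

In both cases $\kappa\ne0$ forces $q\in\Omega$. ∎

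*Proof of Theorem 1.1.* We first check that a blow-up point exists. This is clear for bounded $\Omega$. For $\Omega=\mathbb R^6$ and $0<t<T$, the function $u(t)$ lies in $L^3$ and has bounded first and second derivatives. So $u$ and $\nabla u$ tend to zero as $|x|\to\infty$. By dominated convergence, (2.9) holds with $r=r_0$ and $t_0=T$ for all large $|x_0|$. Hence $u$ stays bounded near time $T$ outside a compact set, and a blow-up point $q$ exists.

By (1.3), for every $K>1$,

$$
\liminf_{t\to T}\int|u|^3dx\ge\lim_{s\to\infty}\int_{1<|y|<K}|w|^3dy=|B_K\setminus B_1| .
$$

This proves the blow-up of the critical norm.

Next, $u_t=\phi_t+\kappa(T-t)^{-2}$ with $|\kappa|=1$, so

$$
\int u_t^2\,dx\ge\frac{|B_1|}{2(T-t)}-\mathcal D .
$$

The energy bound follows from the identity $\frac d{dt}E(u)=-\int u_t^2$ and the integrability of $\mathcal D$.

Finally, let $\Omega$ be bounded. By the local theory [1, 21], $T$ is lower semicontinuous on $L^3$, and $u(t)\in H^1_0(\Omega)$ depends continuously on $u_0$ for $0<t<T$. Suppose $T<\infty$ and let $\delta>0$. Choose $t<T$ with $E(u(t))<-C_\Omega\delta^{-3}$. The same inequality holds for nearby data. By (2.5), their existence times are at most $t+\delta<T+\delta$. Hence $T$ is also upper semicontinuous. ∎

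*Proof of Theorem 1.3.* We again take $(q,T)=(0,0)$. By Theorem 1.2, $0\in\Omega$ and $|\kappa|=1$. By (1.5), $\nabla w$ does not tend to zero in $L^2(B_1)$. Lemma 3.2 then shows that the assumption of Sections 3–5 holds.

**Step 1. The parameters.** By (1.3), (1.5) and the Sobolev–Poincaré inequality,

$$
\|\phi-\iota U_{\Lambda,\xi}\|_{L^3(B_{\sqrt{|t|}})}\to0.\tag{6.1}
$$

We claim that $\max(\Lambda,|\xi|)\le\mu$. Consider the set where $\Lambda\le|x-\xi|\le2\Lambda$ and $(x-\xi)\cdot\xi\ge0$. There $r\ge\max(\Lambda,|\xi|)$ and $U_{\Lambda,\xi}\ge\frac12\Lambda^{-2}$. If the claim failed at times close to $0$, we would have $|\phi|\le\frac18\Lambda^{-2}$ on this set, contrary to (6.1).

Let $\Pi=\int x\,e(\phi)\chi$. We use (1.5) and (6.1) in $B_{K\mu}$, use (4.1) outside it, and let $K\to\infty$. This gives $H\lesssim\mu^2$ and

$$
\begin{aligned}
\int|\phi|\phi\,\chi&=\iota\Lambda^2\int U^2+o(\mu^2),\\
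I&=\frac85\Lambda^2\int U^2+E(U)|\xi|^2+o(\mu^2),\\
\Pi&=E(U)\,\xi+o(\mu).
\end{aligned}\tag{6.2}
$$

Here $E(U)>0$, and we computed

$$
\int\big(r^2e(U)-2U^2\big)=\frac16\int r^2U^3+\int U^2=\frac85\int U^2 .
$$

If $\iota=\kappa$, Lemma 6.1 would apply with $\gamma=0$, which is impossible. So $\iota=-\kappa$. The lemma now applies with $\gamma=\frac58$ and gives

$$
\mu\ge|t|^{5/4+o(1)}.\tag{6.3}
$$

**Step 2. The center.** Put

$$
m(t)=\sqrt{|t|}\,\sup_{t\le t'<0}\frac{\mu(t')}{\sqrt{|t'|}} .
$$

This function is finite and nonincreasing, and $m\ge\mu$. We claim that $\xi=o(m)$.

By (3.4), and by (2.1) with $X$ equal to $\chi$ times a constant vector,

$$
\dot\Pi=-\int x\,N\phi_t\chi-\int h\nabla\phi\,\chi+O(\mu^2A/R).
$$

We have $2|\phi|\nabla\phi=\nabla(|\phi|\phi)$, and $\nabla\phi$ is bounded in $L^2(B_{2R})$ by (1.5). So (4.1) and (5.5) show that the second integral is $o(\mu)/|t|$. The same bound holds for $\int rh^2\chi\lesssim Rt^{-2}H$. Thus, with $v=\phi_t$,

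$$
|\dot\Pi|\lesssim\int_{B_{2R}}rv^2+\mu A+\frac{o(\mu)}{|t|}.
$$

Now use (5.2) with $g=\eta/r$, where $\eta$ is the cut-off of Section 5.1 and $K$ is large. Where $\eta=1$ we have $\frac12g''+2g'=-\frac3{2r}$ and $r^2|u|\lesssim K^{-2}+r^2/R^2$. We estimate the cut-off and source terms as in Proposition 5.1 and obtain

$$
\frac12\frac d{dt}\int r^3\eta v^2+\int_{B_{2R}}rv^2\lesssim\m
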